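\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Spectral function on uniformly non-trapping manifolds]{Spectral Function on Uniformly Non-Trapping Manifolds: the Parnovski--Shterenberg Conjecture in Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Parnovski and Shterenberg conjectured that the spectral function of a Schr\"odinger operator on $\R^n$ has a complete high energy expansion whenever the potential is bounded with all its derivatives. This is known for $n=1$. We prove the corresponding statement in every dimension on simply connected manifolds of bounded geometry and pinched negative curvature. More generally, we prove it on simply connected Gromov hyperbolic manifolds of bounded geometry without conjugate points, a class which contains the line. Neither the metric nor the potential is required to be periodic or to converge at infinity. The main point is that a wave of frequency $\lambda$ stays outgoing for longer than any power of $\lambda$. In negative curvature we also obtain the sharp $L^2\to L^q$ bounds for spectral windows of width $\lambda^{-N}$, for every $N$ and $q>2$. In this generality they were known for width $1/\log\lambda$.
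\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the high energy behaviour of Schr\"odinger operators whose coefficients have no structure at infinity.

Let $(X,g)$ be a complete connected Riemannian manifold of dimension $n\ge1$. We always assume bounded geometry: the injectivity radius is positive, and the curvature tensor is bounded with all its covariant derivatives. We consider
\begin{equation}\label{eq:H}
H=(\nabla+iA)^*(\nabla+iA)+V,
\end{equation}
where the real one-form $A$ and the real function $V$ are bounded with all their covariant derivatives. Adding a constant to $V$ does not affect our two theorems, so we assume $H\ge1$ and put $P=\sqrt H$. The spectral function $e(\lambda;x,y)$ is the kernel of $\one_{(-\infty,\lambda]}(P)$.

The local Weyl law \cite{Ho68} determines $e(\lambda;x,x)$ up to $O(\lambda^{n-1})$, and B\'erard's method \cite{Be} gains a factor $\log\lambda$ in non-positive curvature. Parnovski and Shterenberg \cite{PS} conjectured that on $\R^n$ there is a complete expansion in powers of $\lambda$, for every $V$ as above. The principle behind the conjecture is that such an expansion should exist when there are no geodesic loops, unless waves come back from infinity; see \cite[Section 1]{GPS}. As far as we know, the line is the only manifold on which this has been proved for all $V$. That case is the theorem of Galkowski, Parnovski and Shterenberg \cite{GPS}.

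We shall prove it under a condition on the geodesics alone. We call $X$ \emph{uniformly non-trapping} if there are a Lipschitz function $\varrho\ge0$ and a number $L>0$ such that every geodesic $\gamma$ has a unit speed parametrization with
\begin{equation}\label{eq:UNT}
\varrho\big(\gamma(\pm(t+L))\big)\ge\varrho\big(\gamma(\pm t)\big)+1\qquad\text{for all }t\ge0.
\end{equation}
By Lemma \ref{lem:examples}, this holds in each of the following cases.
\begin{enumerate}
\item[(a)] $X$ is simply connected, has no conjugate points and is Gromov hyperbolic.
\item[(b)] Every geodesic leaves every compact set for good, and there is a proper Lipschitz function $\varrho\ge0$ which outside a compact set is $C^2$ and satisfies $|\nabla\varrho|=1$ and $\nabla^2\varrho\ge\kappa(g-d\varrho^2)$, with $\kappa>0$.
\end{enumerate}
Case (a) contains $\R$, the simply connected manifolds with sectional curvature at most $-\kappa^2$, and the universal covers of closed manifolds with no conjugate points and hyperbolic fundamental group. Case (b) allows conjugate points. It contains the non-trapping asymptotically hyperbolic manifolds.

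Let $a_k$ be the heat coefficients, $e^{-sH}(x,x)\sim(4\pi s)^{-n/2}\sum a_k(x)s^k$ as $s\to0^+$.

\begin{theorem}[Complete asymptotics]\label{thm:main}
Suppose $X$ is uniformly non-trapping and no geodesic issuing from $x$ returns to $x$. Then for every $\ell\ge1$,
\begin{equation}\label{eq:main}
e(\lambda;x,x)=\frac1{(4\pi)^{n/2}}\sum_{k=0}^{\ell-1}\frac{a_k(x)}{\Gamma(n/2-k+1)}\,\lambda^{n-2k}+O(\lambda^{n-2\ell}),\qquad\lambda\to\infty.
\end{equation}
In case {\rm(a)} this holds for all $x\in X$, uniformly in $x$.
\end{theorem}

In even dimensions $e(\lambda;x,x)$ is therefore a polynomial in $\lambda^2$ up to $O(\lambda^{-\infty})$. In every dimension, \eqref{eq:main} implies that the spectrum of $P$ meets $[\lambda,\lambda+\lambda^{-N}]$ for all $\lambda\ge\lambda_0(N)$. So the spectral gaps have length $O(\lambda^{-\infty})$. For earlier gap estimates on hyperbolic space, see Karp and Peyerimhoff \cite{KP}.

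Our second result controls such short intervals in $L^q$. Let
$$\mu(q)=\max\Big\{n\Big(\frac12-\frac1q\Big)-\frac12,\ \frac{n-1}2\Big(\frac12-\frac1q\Big)\Big\}.$$

\begin{theorem}[Restriction estimates]\label{thm:restriction}
Suppose $n\ge2$ and $X$ is simply connected with sectional curvature at most $-\kappa^2<0$. For every $N$ and $2<q\le\infty$,
\begin{equation}\label{eq:restriction}
\|\one_{[\lambda,\lambda+\delta]}(P)\|_{L^2\to L^q}\le C_{N,q}\,\lambda^{\mu(q)}\delta^{1/2},\qquad\lambda\ge1,\quad\lambda^{-N}\le\delta\le1.
\end{equation}
\end{theorem}

Summing \eqref{eq:restriction} over $1/\delta$ adjacent windows gives back Sogge's sharp estimate \cite{So} for $\delta=1$, so the right side is optimal. For the Laplacian on manifolds of bounded geometry and pinched negative curvature, Huang, Sogge, Tao and Zhang \cite{HSTZ} proved \eqref{eq:restriction} with $\delta=1/\log\lambda$. They do not need simple connectivity. See \cite{Zh} for further results at that scale. Chen and Hassell \cite{CH} reached all $\delta>0$ on non-trapping asymptotically hyperbolic manifolds, and \cite{HSTZ} allows trapping on negatively curved even asymptotically hyperbolic surfaces. Both use the conformal compactification.

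The earlier proofs of complete expansions for $n\ge2$ also use structure at infinity. Popov and Shubin \cite{PoSh} and Vainberg \cite{Va} treated compactly supported perturbations by means of scattering theory. Periodic and certain almost periodic potentials were treated in \cite{PS} by gauge transforms. On the line, \cite{GPS} replaces $V$ by a potential of very long period and then performs a sequence of gauge transforms. For a general operator \eqref{eq:H} one cannot count on a limiting absorption principle: already on the line the spectrum may be pure point or singular continuous at high energy \cite[Section 1]{GPS}.

We use instead that \eqref{eq:UNT} separates the incoming and outgoing parts of phase space by a layer which each geodesic crosses once, in bounded time. The layer is in general not compact, but it is defined by a function with bounded derivatives. The errors in a positive commutator argument are confined to this layer, where the commutator itself controls them. So they do not build up, and a wave of frequency $1/h$ is outgoing at time $t$ up to $O(h^\infty t^{1/2})$. Theorem \ref{thm:main} then follows from a Tauberian argument. For Theorem \ref{thm:restriction} we observe that a wave which is outgoing from $x$ and incoming to $y$ lives near the segment $[x,y]$. This turns dispersion at the single time $\log^2(1/h)$ into dispersion at all later polynomial times.

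The commutator induction is H\"ormander's \cite{Ho71}, and escape functions built by integration along the flow are classical \cite{GM}. Wave propagation for polynomial times is converted into spectral information in \cite{GPS} as well. Outgoing and incoming microlocalizations were used for global dispersive estimates by Hassell and Zhang \cite{HZ} and by Chen \cite{Ch}. The localization near $[x,y]$ is a wave analogue of Ancona's inequality for Green functions \cite{An}.

We stress that the conjecture on $\R^n$, $n\ge2$, is not covered. There \eqref{eq:UNT} fails, since a limit of the functions $\varrho(kx)/k$ would be Lipschitz and nowhere differentiable.

Section \ref{sec:geometry} constructs the escape function, and Section \ref{sec:propagators} collects the standard tools. The commutator argument is in Section \ref{sec:energy}. Sections \ref{sec:disp1} and \ref{sec:disp2} give the pointwise estimates on and off the diagonal. Both theorems are proved in Section \ref{sec:proofs}, apart from a lemma on the Hadamard coefficients which is left to the last section.

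\section{Escape functions on uniformly non-trapping manifolds}\label{sec:geometry}

We begin with the two classes of examples.

\begin{lemma}\label{lem:examples}
Condition \eqref{eq:UNT} holds in cases {\rm(a)} and {\rm(b)}. In case {\rm(a)} one may take $\varrho=d(x,\cdot)$ for any $x$, with $\gamma(0)$ a point of $\gamma$ nearest to $x$ and with $L$ independent of $x$.
\end{lemma}

\begin{proof}
In case (a) all geodesics are minimizing. In a Gromov hyperbolic geodesic space there is a constant $C$ such that every segment $[p,p']$ satisfies
$$d(x,[p,p'])\le\tfrac12\big(d(x,p)+d(x,p')-d(p,p')\big)+C;$$
see \cite[Chapter III.H]{BH}. Take $p=\gamma(0)$ and $p'=\gamma(t)$. The left side is then $d(x,p)$, so
$$|t|-2C\le d(x,\gamma(t))-d(x,\gamma(0))\le|t|.$$
Thus $L=2C+1$ works.

In case (b), let the assumptions on $\varrho$ hold on $\{\varrho\ge\varrho_0\}$. There $\nu=(\varrho\circ\gamma)'$ satisfies $|\nu|\le1$ and $\nu'\ge\kappa(1-\nu^2)$. If $\gamma(t_0)$ lies in this region and $\nu(t_0)\ge0$, it follows that
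\begin{equation}\label{eq:tanh}
\nu(t)\ge\tanh\kappa(t-t_0),\qquad t\ge t_0.
\end{equation}
Hence a geodesic which leaves $\{\varrho\le\varrho_0\}$ never returns. By compactness the time spent in that set is bounded by some $T_1$. Place $t=0$ at a minimum of $\varrho\circ\gamma$. Then $\pm\nu(\pm t)\ge\tanh\kappa$ for $t\ge T_1+1$. Since $\varrho$ is Lipschitz, \eqref{eq:UNT} holds for large $L$.
\end{proof}

Now let $X$ be uniformly non-trapping. By bounded geometry, $\varrho$ is within distance $1$ of a smooth non-negative function whose derivatives of positive order are all bounded. We replace $\varrho$ by this function and $L$ by $3L$, which preserves \eqref{eq:UNT}.

Let $g^t$ be the geodesic flow on $S^*X$. Fix a parametrization satisfying \eqref{eq:UNT} on each orbit, and let $\tau(\zeta)$ be the parameter of $\zeta\in S^*X$. Then
\begin{equation}\label{eq:tau}
\tau\circ g^t=\tau+t,\qquad|\tau|\le(\varrho+1)L.
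\end{equation}
The function $\tau$ need not be continuous, so we construct smooth substitutes. We write $C_b^\infty$ for the functions which are bounded with all their derivatives.

\begin{lemma}[Escape function]\label{lem:escape}
There are $f_\pm\in C_b^\infty(S^*X;[0,1])$ such that $f_\pm=1$ where $\pm\tau\ge0$ and $f_\pm=0$ where $\pm\tau\le-L$. For each $\beta>L+1$ there is $F\in C_b^\infty(S^*X)$ such that
\begin{enumerate}
\item[(i)] $F\le\max(\tau+L,0)$;
\item[(ii)] $F\le\beta$ implies $\tau\le\beta$;
\item[(iii)] $\partial_t(F\circ g^t)|_{t=0}=1$ on $\{\beta-1\le F\le\beta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $f_\pm=\vartheta(\varrho\circ g^{\pm L}-\varrho)$. These functions are in $C_b^\infty$, because $g^t$ has bounded derivatives for bounded $t$. They take the stated values by \eqref{eq:UNT}. With $T=\beta+L+1$, put
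$$F=\int_0^Tf_+\circ g^{-s}\,ds.$$
The integrand is $1$ for $s\le\tau$ and $0$ for $s\ge\tau+L$. Hence $\min(T,\tau)\le F\le\max(\tau+L,0)$, which gives (i) and (ii). The derivative of $F$ along the flow is $f_+-f_+\circ g^{-T}$. If $\beta-1\le F\le\beta$, then $0<\tau\le\beta$. So the first term is $1$ and the second is $0$.
\end{proof}

\section{Wave propagators via functional calculus}\label{sec:propagators}

Let $0<h\le1$ and $U(t)=e^{-itP}$. For real $\varphi\in C_c^\infty(1/4,4)$ we denote the kernel of $U(t)\varphi(hP)$ by $K_h(t,y,x)$. Note that $K_h(-t,y,x)=\overline{K_h(t,x,y)}$. We fix a real $\psi\in C_c^\infty(1/8,8)$ equal to $1$ on $[1/6,6]$.

We first recall the semiclassical calculus. Let $S$ be the class of symbols of order zero on $T^*X$, with estimates uniform in $h$ and over normal coordinate charts. Let $S_0\subset S$ consist of the symbols supported in $\{1/8\le|\xi|\le8\}$. Functions on $S^*X$ are extended to $\xi\ne0$ with homogeneity zero, and $g^t$ is extended as the Hamilton flow of $|\xi|$.

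Take a uniform partition of unity $\sum\chi_j^2=1$ subordinate to normal coordinate balls of diameter at most $1$ and bounded overlap \cite{Sh}. Set $\Op(a)=\sum\chi_j\Op_h^w(a)\chi_j$, using the Weyl quantization on half-densities in each chart. Then $\Op(a)$ is uniformly bounded on $L^2$, we have $\Op(a)^*=\Op(\bar a)$, and functions of $x$ act by multiplication. The following facts hold modulo operators of norm $O(h^\infty)$, uniformly for bounded families of symbols.
\begin{enumerate}
\item[(P1)] $\Op(a)\Op(b)=\Op(ab+hc)$ and $\frac ih[\Op(a),\Op(b)]=\Op(\{a,b\}+hc')$, where $c,c'\in S$ are supported in $\supp a\cap\supp b$. The symbol $c'$ vanishes wherever $b$ is locally constant.
\item[(P2)] If $a\in S_0$ and $|b|$ is bounded below on $\supp a$, then $\Op(a)=\Op(c)\Op(b)$ for some $c\in S_0$.
\item[(P3)] For $m\in C_c^\infty(0,\infty)$ we have $m(hP)=\Op(m(|\xi|)+hc)$, where $c\in S$ is supported in $\{|\xi|\in\supp m\}$.
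\item[(P4)] For $a\in S_0$ and bounded $t$ we have $\Op(a)U(t)=U(t)\Op(a_t)$, where $a_t\in S_0$ is supported in $g^{-t}(\supp a)$.
\end{enumerate}
See \cite[Chapters 4, 11, 14, 15]{Zw}. The symbolic constructions are local, and bounded geometry and bounded overlap make the remainder estimates uniform on $X$.

Uniform elliptic regularity and Sobolev embedding give $|u(x)|\le C\|P^nu\|_{L^2}$. Therefore
\begin{equation}\label{eq:sobolev}
\|m(P)\delta_x\|_{L^2}\le C\sup_{s\ge1}s^n|m(s)|,\qquad|m(P)(y,x)|\le C\sup_{s\ge1}s^{2n}|m(s)|.
\end{equation}
For an even Schwartz function $m$ we have $m(P)=\pi^{-1}\int_0^\infty\hat m(t)\cos(tP)\,dt$, and $\cos(tP)$ propagates at unit speed. Fix an even Schwartz function $\rho\ne0$ such that $\hat\rho$ is non-negative and supported in $[-1/4,1/4]$. Then $\rho>0$ on $[0,4]$, and
\begin{equation}\label{eq:vx}
v_x=\rho(hP)\delta_x\quad\text{satisfies}\quad\supp v_x\subset B(x,h),\quad\|v_x\|_{L^2}\le Ch^{-n}.
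\end{equation}

Finally we recall the Hadamard parametrix \cite[Section 17.4]{Ho3}. Fix $x$. For $y$ within the injectivity radius, let $r=d(x,y)$ and $y_s=\exp_x(s\exp_x^{-1}y)$, and write the volume as $J\,r^{n-1}dr\,d\omega$. Define
\begin{equation}\label{eq:transport}
u_0(y)=J^{-1/2}e^{-i\int_{[x,y]}A},\qquad u_k(y)=-u_0(y)\int_0^1s^{k-1}(u_0^{-1}Hu_{k-1})(y_s)\,ds.
\end{equation}
These are also the transport equations for the heat kernel, so $u_k(x)=a_k(x)$. With $D=-(2s)^{-1}\partial_s$, put
$$E_k(t,r)=\frac{\one_{t>0}}{(2\pi)^n}\int_{\R^n}e^{ir\xi_1}\Big(D^k\frac{\sin ts}s\Big)\Big|_{s=|\xi|}\,d\xi.$$
For large $k$ this is a constant multiple of $\one_{t>0}(t^2-r^2)_+^{k-(n-1)/2}$. For $t$ less than the injectivity radius,
$$(\partial_t^2+H)\sum_{k\le\ell}u_kE_k=\delta(t)\delta_x+(Hu_\ell)E_\ell.$$
If $\hat m$ is supported in such times, Duhamel's formula gives
\begin{equation}\label{eq:hadamard}
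m(P)(y,x)=\sum_{k\le\ell}\frac{u_k(y)}{(2\pi)^n}\int_{\R^n}e^{ir\xi_1}(D^km)(|\xi|)\,d\xi+\frac1\pi\int_0^\infty\hat m(t)\,\partial_tR_\ell(t,y)\,dt,
\end{equation}
where $R_\ell(t)=-\int_0^tP^{-1}\sin((t-t')P)\,(Hu_\ell)E_\ell(t')\,dt'$. Given $j$, for large $\ell$ the function $R_\ell$ is $C^j$ in $t\in\R$, vanishes for $t\le0$, and satisfies
\begin{equation}\label{eq:remainder}
|\partial_t^jR_\ell(t,y)|\le C\int_0^t\big\|(Hu_\ell)\,\partial_t^jE_\ell(t')\big\|_{W^{n,2}(X)}\,dt'.
\end{equation}
For small $t$ this is bounded uniformly in $x$ and $y$.

\section{Energy estimates for wave propagators at high energy}\label{sec:energy}

We now show that a wave issuing from $\{\varrho\le R\}$ becomes outgoing and stays so.

\begin{proposition}[Energy estimates]\label{prop:energy}
Suppose $X$ is uniformly non-trapping, and let $R,M\ge0$. There is $T_0\ge1$ with the following property. If $a\in S_0$ vanishes where $\pm\tau>M$, then for every $N$,
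\begin{equation}\label{eq:energy}
\big\|\Op(a)\,U(\pm t)\varphi(hP)\,\one_{\{\varrho\le R\}}\big\|_{L^2\to L^2}\le C_Nh^Nt^{1/2},\qquad t\ge T_0.
\end{equation}
The constants depend on $a$ only through its seminorms, and on $\varrho$ only through $L$ and the bounds for its derivatives.
\end{proposition}

\begin{proof}
We treat the upper sign. For the lower one, replace $P$, $g^t$, $\tau$ by $-P$, $g^{-t}$, $-\tau$ throughout.

Take $F$ from Lemma \ref{lem:escape} with $\beta=M+L+2$, so that $\supp a\subset\{F\le\beta-2\}$. Put $T_0=\beta+(R+2)L+1$. Let $u(t)=U(t)\varphi(hP)u_*$, where $\|u_*\|=1$ and $u_*$ is supported in $\{\varrho\le R\}$.

If $b\in S_0$ is supported in $\{F\le\beta\}$, then $\tau<-(R+2)L$ on $g^{-T_0}(\supp b)$. By \eqref{eq:tau} this set lies over $\{\varrho>R+1\}$. So (P4), (P3) and (P1) give
\begin{equation}\label{eq:initial}
\|\Op(b)u(T_0)\|=O(h^\infty).
\end{equation}

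$\bullet$ Step 1: the commutator.

Fix $\beta-1<s_0<s_1<\beta$. Choose a smooth function $\omega$ on $(-\infty,s_1)$ which vanishes for $s\le s_0$, is positive on $(s_0,s_1)$, and equals $(s_1-s)^{-1}$ near $s_1$. Put
$$G(s)=\exp\Big(-\int_{-\infty}^s\omega^2\Big),\qquad w=\sqrt2\,\omega G,$$
and extend both functions by zero to $s\ge s_1$. They are smooth, $G=1$ for $s\le s_0$, $w>0$ on $(s_0,s_1)$, and $(G^2)'=-w^2$.

Choose real $p,\theta\in C_c^\infty(0,\infty)$ with $p(s)=s$ on $[1/16,16]$ and $\theta=1$ near $\supp p$. Define the self-adjoint operators
$$Q=p(hP),\qquad B=\Op\big(\theta(|\xi|)G(F)\big),\qquad W=\Op\big(\psi(|\xi|)w(F)\big).$$
Over $\{|\xi|\in\supp p\}$, the symbol of $B$ is locally constant outside $\{s_0\le F\le s_1\}$. By (P1) and (P3), the full symbol of $[Q,B]$ is therefore supported in this layer. There $\{|\xi|,F\}=1$, by Lemma \ref{lem:escape}(iii). Since $[Q,B^2]=[Q,B]B+B[Q,B]$, we obtain
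$$\psi(hP)\,\frac ih[Q,B^2]\,\psi(hP)=-W^2+h\Op(c)+O(h^\infty),$$
where $c\in S_0$ is supported in $\{s_0\le F\le s_1,\ |\xi|\in\supp\psi\}$.

We have $\partial_tu=-ih^{-1}Qu$ and $u=\psi(hP)u$. We differentiate $\|Bu\|^2$, integrate from $T_0$, and use \eqref{eq:initial}. For all $T\ge T_0$ this gives
\begin{equation}\label{eq:identity}
\|Bu(T)\|^2+\int_{T_0}^T\|Wu\|^2\,dt\le h\int_{T_0}^T|\langle\Op(c)u,u\rangle|\,dt+O(h^\infty)\,T.
\end{equation}

$\bullet$ Step 2: the induction.

Let $\mathcal L$ be the set of $b\in S_0$ supported in $\{F\in I\}$ for some compact interval $I\subset(\beta-1,\beta)$ independent of $h$. We claim that for every integer $k\ge0$,
\begin{equation}\label{eq:induction}
\int_{T_0}^T\|\Op(b)u\|^2\,dt\le C_{k,b}\,h^kT\qquad\text{for all }b\in\mathcal L,\ T\ge T_0.
\end{equation}
For $k=0$ this follows from unitarity. Assume it for $k$, and take any $s_0,s_1$ as in Step 1. There is a real $c_1\in\mathcal L$ equal to $1$ near $\supp c$, and
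$$\Op(c)=\Op(c_1)\Op(c)\Op(c_1)+O(h^\infty).$$
So $|\langle\Op(c)u,u\rangle|\le C\|\Op(c_1)u\|^2+O(h^\infty)$, and \eqref{eq:identity} yields
\begin{equation}\label{eq:gain}
\|Bu(T)\|^2+\int_{T_0}^T\|Wu\|^2\,dt\le Ch^{k+1}T.
\end{equation}

Given $b\in\mathcal L$, choose $s_0,s_1$ with $I\subset(s_0,s_1)$. Let $\psi_0\in C_c^\infty(1/6,6)$ equal $1$ on $[1/4,4]$, so that $u=\psi_0(hP)u$. The symbol of $W$ is bounded below on the support of the symbol of $\Op(b)\psi_0(hP)$. By (P2),
$$\|\Op(b)u\|\le C\|Wu\|+O(h^\infty).$$
This proves \eqref{eq:induction} for $k+1$.

Hence \eqref{eq:gain} holds for every $k$. The symbol of $B$ equals $1$ on $\supp a$, so (P2) gives \eqref{eq:energy}.
\end{proof}

\section{Dispersive estimates for wave propagators I}\label{sec:disp1}

On the diagonal, the energy estimates show that the wave does not return.

\begin{proposition}[Dispersive estimates I]\label{prop:disp1}
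Suppose $X$ is uniformly non-trapping and $x\in X$. There is $T_0>0$ such that, for every $N$,
\begin{equation}\label{eq:disp1}
|K_h(t,x,x)|\le C_Nh^N|t|^{1/2},\qquad|t|\ge T_0.
\end{equation}
If no geodesic issuing from $x$ returns to $x$, then any $T_0>0$ may be used. In case {\rm(a)} the constants are independent of $x$.
\end{proposition}

\begin{proof}
We may assume that $t>0$ and $h$ is small. With $\varphi_1=\varphi/\rho^2$,
$$K_h(t,x,x)=\langle\psi(hP)U(t)\varphi_1(hP)v_x,v_x\rangle.$$
Choose $R$ with $B(x,1)\subset\{\varrho\le R\}$. Let $\chi\in C_b^\infty(X)$ equal $1$ on $\{\varrho\le R\}$ and be supported in $\{\varrho\le R+1\}$. Then $v_x=\chi v_x$ and $\chi\psi(hP)=\Op(a)+O(h^\infty)$. By \eqref{eq:tau}, $a\in S_0$ vanishes where $\tau>(R+2)L$. Proposition \ref{prop:energy} and \eqref{eq:vx} now give \eqref{eq:disp1}. In case (a) we start from $\varrho=d(x,\cdot)$, so all constants are uniform.

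Suppose there is no loop at $x$, and let $\epsilon>0$. By compactness there is a ball $\Omega$ centred at $x$ such that no geodesic starting in $\Omega$ lies in $\Omega$ at a time $t\in[\epsilon,T_0]$. In case (a) its radius may be taken to be $\epsilon/3$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on the ball of half the radius. By (P4),
$$\chi\psi(hP)U(t)\varphi_1(hP)\chi=O(h^\infty),\qquad\epsilon\le t\le T_0.$$
Since $v_x=\chi v_x$, the estimate extends to $t\ge\epsilon$.
\end{proof}

\section{Dispersive estimates for wave propagators II}\label{sec:disp2}

In this section $X$ is as in Theorem \ref{thm:restriction}, and $x,y$ are arbitrary.

\begin{proposition}[Dispersive estimates II]\label{prop:disp2}
Let $c_0=(n-1)\kappa/4$. For every $N$ and $1\le|t|\le h^{-N}$,
\begin{equation}\label{eq:disp2}
|K_h(t,y,x)|\le C_Nh^{-\frac{n+1}2}e^{-c_0|t|}\Big(1+\frac{\big||t|-d(x,y)\big|}h\Big)^{-2}+C_Nh^N.
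\end{equation}
\end{proposition}

The injectivity radius is now infinite, so \eqref{eq:hadamard} holds without restriction on the time. We need the following bounds, which are proved in Section \ref{sec:hadamard}.

\begin{lemma}[Hadamard coefficients]\label{lem:hadamard}
For all $j,k$ there is $C$, independent of $x$, such that
$$|\nabla^j(r^2)|\le C(1+r)^C,\qquad|\nabla^ju_k|\le C(1+r)^CJ^{-1/2}.$$
\end{lemma}

We may assume that $t>0$ and $h$ is small. Put $t_h=\log^2(1/h)$, and write $K_h(t)$ as the kernel of $m(P)$, where
$$m(s)=e^{-it|s|}\varphi(h|s|),\qquad\hat m(t')=h^{-1}\sum_\pm\hat\varphi\big((t\pm t')/h\big).$$

\begin{proof}[Proof of \eqref{eq:disp2} for $t\le2t_h$]
We use \eqref{eq:hadamard}. For $s>0$ we have $D^km(s)=(ht)^ke^{-its}\varphi_k(hs)$, where $ht\le1$ and $\varphi_k$ ranges over a bounded subset of $C_c^\infty(1/4,4)$. The usual stationary phase estimate for the Euclidean wave kernel bounds the $k$th term by
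$$C_{N'}|u_k(y)|\,h^{-\frac{n+1}2}(1+|t-r|/h)^{-N'}$$
for any $N'$. Volume comparison gives $J\ge(\sinh(\kappa r)/\kappa r)^{n-1}$, so $|u_k|\le Ce^{-c_0r}$. If $|t-r|\le1$ we obtain the first term of \eqref{eq:disp2}. Otherwise we obtain $O(h^\infty)$.

For the remainder, note that $J^{-1}d\mathrm{vol}=r^{n-1}dr\,d\omega$. So Lemma \ref{lem:hadamard} and \eqref{eq:remainder} give
$$|\partial_t^{2j+1}R_\ell(t',y)|\le C(1+t')^C$$
when $\ell$ is large in terms of $j$. Write $m=s^{2j}m_j$. Then $m_j$ is $h^{2j}$ times a function of the same form as $m$, and $\hat m=(-1)^j\partial^{2j}\hat m_j$. Integrating by parts $2j$ times, we bound the remainder by $Ch^{2j}t^C$. Since $t\le2t_h$ and $j$ is arbitrary, this is acceptable.
\end{proof}

In particular, for every choice of $\varphi$,
\begin{equation}\label{eq:onetime}
\sup_{x,y}|K_h(\pm t_h,y,x)|=O(h^\infty).
\end{equation}

\begin{proof}[Proof of \eqref{eq:disp2} for $2t_h\le t\le h^{-N}$]
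We show that $K_h(t,y,x)=O(h^\infty)$.

$\bullet$ Case 1: $d(x,y)>t+1$.

By finite propagation speed, we may multiply $\hat m$ by an even cutoff which vanishes for $|t'|\le t+1/2$ and equals $1$ for $|t'|\ge t+1$. The new multiplier is $O(h^\infty(1+|s|)^{-2n})$, and \eqref{eq:sobolev} applies.

$\bullet$ Case 2: $d(x,y)\le t+1$.

Let $\varphi_0\in C_c^\infty(1/4,4)$ be real and equal to $1$ on $\supp\varphi$. Then $K_h(t,y,x)=\langle\psi(hP)u,v\rangle$, where
$$u=U(t-t_h)(\varphi/\rho)(hP)v_x,\qquad v=U(-t_h)(\varphi_0/\rho)(hP)v_y.$$
Both functions have $L^2$ norm $O(h^{-n})$, and $\|v\|_{L^\infty}=O(h^\infty)$ by \eqref{eq:onetime}.

Let $\tau_x,f^x_\pm$ and $\tau_y,f^y_\pm$ be the functions of Section \ref{sec:geometry} associated with $d(x,\cdot)$ and $d(y,\cdot)$. Thus $\tau_x$ is the time elapsed since the closest approach to $x$. Fix $M$ with $\tanh\kappa M\ge1/\sqrt2$, and put
$$f_1=f^x_+\circ g^{-M-L},\qquad f_2=f^y_-\circ g^{M+L}.$$
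Write $\psi(hP)=\Op(b)+O(h^\infty)$ with $b\in S_0$, and split $b=b_1+b_2+b_3$, where
$$b_1=(1-f_1)b,\qquad b_2=f_1(1-f_2)b,\qquad b_3=f_1f_2b.$$
The symbol $b_1$ vanishes where $\tau_x>M+L$, and $b_2$ vanishes where $-\tau_y>M+L$. By Proposition \ref{prop:energy},
$$\|\Op(b_1)u\|+\|\Op(b_2)^*v\|=O(h^\infty).$$

It remains to consider $b_3$. If $b_3(z,\xi)\ne0$, then $\tau_x>M$ and $\tau_y<-M$ at $(z,\xi)$. By Hessian comparison, \eqref{eq:tanh} applies to $d(x,\cdot)$ from the time of closest approach. It is trivial if the geodesic passes through $x$. Hence $\xi$ makes an angle at most $\pi/4$ with $\nabla d(x,\cdot)$. Likewise $-\xi$ makes an angle at most $\pi/4$ with $\nabla d(y,\cdot)$.

The triangle $xzy$ therefore has an angle at least $\pi/2$ at $z$. Comparison with the plane of curvature $-\kappa^2$ shows that $d(z,[x,y])\le1/\kappa$. By the definition of $\Op$,
$$\Op(b_3)^*=\Op(b_3)^*\one_Z,\qquad Z=\{z:d(z,[x,y])\le1+1/\kappa\}.$$
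The tube $Z$ has volume at most $C(1+d(x,y))\le Ch^{-N}$. Consequently
$$\|\Op(b_3)^*v\|\le Ch^{-N/2}\|v\|_{L^\infty}=O(h^\infty).$$
All three contributions to $\langle\Op(b)u,v\rangle$ are thus $O(h^\infty)$.
\end{proof}

\section{Spectral asymptotics and restriction estimates}\label{sec:proofs}

Throughout this section $\lambda$ is large, $h=1/\lambda$, and $\varphi$ takes values in $[0,1]$ and equals $1$ on $[1/2,2]$. We abbreviate $e(\lambda;x,x)$ to $e(\lambda)$.

\begin{lemma}[Removal of smoothing]\label{lem:tauber}
Assume \eqref{eq:disp1}. Let $\sigma$ be an even Schwartz function such that $\hat\sigma$ has compact support and equals $1$ on $[-T_0,T_0]$. Put $m_\lambda=\sigma*\one_{[-\lambda,\lambda]}$. Then
$$e(\lambda)=m_\lambda(P)(x,x)+O(\lambda^{-\infty}).$$
\end{lemma}

\begin{proof}
Let $\Theta=\one_{[0,\infty)}$ and $\Theta_T(s)=\int_{-\infty}^{Ts}\sigma$. Then
\begin{equation}\label{eq:theta}
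|\Theta(s)-\Theta_T(s)|\le C_k(1+T|s|)^{-k}\qquad\text{for all }k.
\end{equation}
We have $m_\lambda(s)=\Theta_1(\lambda-s)-\Theta_1(-\lambda-s)$. The positive measure $de$ is supported in $[1,\infty)$ and grows polynomially, by \eqref{eq:sobolev}. With $d\nu(s)=\varphi(hs)\,de(s)$, it follows that
$$e(\lambda)-m_\lambda(P)(x,x)=\int(\Theta-\Theta_1)(\lambda-s)\,d\nu(s)+O(\lambda^{-\infty}).$$
The Fourier transform of $\nu$ is $\hat\nu(t)=K_h(t,x,x)$.

Fix $N$ and put $T=\lambda^N$. The Fourier transform of $\Theta_T-\Theta_1$ is $(\hat\sigma(t/T)-\hat\sigma(t))/it$. It is bounded and supported in $T_0\le|t|\le CT$. By \eqref{eq:disp1},
$$\int(\Theta_T-\Theta_1)(\lambda-s)\,d\nu(s)=O(\lambda^{-\infty}).$$
On the other hand $\nu\ge0$, so we may majorize an interval $I$ of length $1/T$ by a Fej\'er kernel. Using \eqref{eq:sobolev} for $|t|\le T_0$ and \eqref{eq:disp1} for the other times, we get
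$$\nu(I)\le\frac CT\int_{-T}^T|\hat\nu(t)|\,dt\le C\lambda^{2n-N}.$$
By \eqref{eq:theta}, $\int|\Theta-\Theta_T|(\lambda-s)\,d\nu(s)\le C\lambda^{2n-N}$. Since $N$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:disp1}, we may apply Lemma \ref{lem:tauber} with $\hat\sigma$ supported in an arbitrarily small fixed interval. So $m_\lambda(P)(x,x)$ is given by \eqref{eq:hadamard} with $r=0$, and we may take as many terms as we wish.

We have $\hat m_\lambda(t)=2\hat\sigma(t)\sin(\lambda t)/t$. Given $j$, for large $\ell$ the function $\hat\sigma(t)t^{-1}\partial_tR_\ell(t,x)$ is $C^j$ on $\R$ with compact support. Hence the remainder in \eqref{eq:hadamard} is $O(\lambda^{-j})$.

For the main terms write $m_\lambda(s)=\tilde m(s^2)$. Let $\chi_+^\alpha$ be the distribution $z_+^\alpha/\Gamma(\alpha+1)$, continued analytically in $\alpha$, so that $(\chi_+^\alpha)'=\chi_+^{\alpha-1}$. Polar coordinates give
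$$\int_{\R^n}(D^km_\lambda)(|\xi|)\,d\xi=\pi^{n/2}\big\langle\chi_+^{n/2-1},(-1)^k\tilde m^{(k)}\big\rangle=\pi^{n/2}\big\langle\chi_+^{n/2-k-1},\tilde m\big\rangle.$$
Replacing $\tilde m$ by $\one_{(-\infty,\lambda^2]}$ changes the last pairing by $O(\lambda^{-\infty})$. Indeed, on $[0,\lambda^2/4]$ the function $\tilde m-1$ is $O(\lambda^{-\infty})$ with all its derivatives. Up to $O(\lambda^{-\infty})$, the rest of the difference is a constant multiple of
$$\int_{\lambda/2}^\infty(\Theta_1-\Theta)(\lambda-s)\,s^{n-2k-1}\,ds.$$
The function $\Theta_1-\Theta$ decays rapidly. All its moments vanish, because its Fourier transform vanishes near $0$. Taylor expansion of $s^{n-2k-1}$ at $\lambda$ shows that the integral is $O(\lambda^{-\infty})$.

The $k$th term of \eqref{eq:hadamard} is therefore $(4\pi)^{-n/2}a_k(x)\chi_+^{n/2-k}(\lambda^2)+O(\lambda^{-\infty})$. This proves \eqref{eq:main}. In case (a) every estimate used is uniform in $x$.
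\end{proof}

\begin{remark}
If there are loops at $x$, Lemma \ref{lem:tauber} still applies with the finite $T_0$ of Proposition \ref{prop:disp1}. By finite propagation speed, $e(\lambda;x,x)$ is then determined up to $O(\lambda^{-\infty})$ by the coefficients of $H$ in a fixed ball about $x$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:restriction}]
For bounded $\lambda$ the result follows from \eqref{eq:sobolev}.

We first take $\delta=1$. Let $\Delta\ge0$ be the Laplacian and $\Pi_j=\one_{[j,j+1)}(\sqrt\Delta)$. Sogge's estimate $\|\Pi_j\|_{L^2\to L^q}\le C(1+j)^{\mu(q)}$ holds on every manifold of bounded geometry; see \cite{So} and \cite[Section 1]{HSTZ}. Suppose $u=\one_{[\lambda,\lambda+1]}(P)u$. Since $H-\Delta$ has order one, for every $k$ we have
$$\|u\|_{W^{k,2}}\le C\lambda^k\|u\|,\qquad\|(\Delta-\lambda^2)u\|_{W^{k,2}}\le C\lambda^{k+1}\|u\|.$$
Hence
$$\sum_j(1+|j-\lambda|)^2(1+j/\lambda)^{2n}\|\Pi_ju\|^2\le C\|u\|^2.$$
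The Cauchy--Schwarz inequality now gives $\|u\|_{L^q}\le C\lambda^{\mu(q)}\|u\|$.

For general $\delta$, choose an even Schwartz function $\eta\ge\one_{[-1,1]}$ with $\hat\eta$ supported in $[-1,1]$. Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(t-j)=1$. Then
$$\one_{[\lambda,\lambda+\delta]}(P)\le\eta\Big(\frac{P-\lambda}\delta\Big)\varphi(hP)=\frac\delta{2\pi}\sum_{|j|\le1+\lambda^N}\Lambda_j,$$
where
$$\Lambda_j=\int\chi(t-j)\,\hat\eta(\delta t)\,e^{it\lambda}\,U(t)\varphi(hP)\,dt.$$
By $TT^*$ it suffices to prove that $\sum_j\|\Lambda_j\|_{L^{q'}\to L^q}\le C\lambda^{2\mu(q)}$.

For $|j|\le1$, $\Lambda_j$ is a function of $P$ which is supported in $[\lambda/4,4\lambda]$ and bounded by $C(1+|s-\lambda|)^{-2}$. The case $\delta=1$ gives $\|\Lambda_j\|_{L^{q'}\to L^q}\le C\lambda^{2\mu(q)}$.

For $|j|\ge2$ we have $\|\Lambda_j\|_{L^2\to L^2}\le C$. Integrating \eqref{eq:disp2} in $t$ gives, for any $N'>N$,
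$$\|\Lambda_j\|_{L^1\to L^\infty}\le C\big(\lambda^{\frac{n-1}2}e^{-c_0|j|}+\lambda^{-N'}\big).$$
With $\alpha=1-2/q>0$, interpolation yields
$$\|\Lambda_j\|_{L^{q'}\to L^q}\le C\big(\lambda^{\frac{n-1}2\alpha}e^{-c_0\alpha|j|}+\lambda^{-N'\alpha}\big).$$
We have $(n-1)\alpha/2\le2\mu(q)$. Taking $N'>N/\alpha$ and summing over $j$ completes the proof.
\end{proof}

\section{Growth of the Hadamard coefficients}\label{sec:hadamard}

We finally prove Lemma \ref{lem:hadamard}. The exponential bounds of \cite{Be} do not suffice at time $t_h$. Polynomial bounds of the kind we need appear, for WKB amplitudes of hyperbolic flows, in \cite{Ana,NZ}. Since $X$ need not have a compact quotient, we give a direct argument.

\begin{proof}[Proof of Lemma \ref{lem:hadamard}]
Call a function or tensor \emph{tempered} if it and each of its covariant derivatives is $O((1+r)^C)$ for some $C$, uniformly in $x$.

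Let $y$ range over a normal coordinate ball of radius one. Put $\Gamma(s,y)=y_s$ and $\Gamma'=\partial_s\Gamma$, so that $|\Gamma'|=r$. For a sequence $\alpha=(i_1,\dots,i_l)$ of coordinate indices, let
$$Y_\alpha=\nabla_{i_1}\cdots\nabla_{i_{l-1}}\partial_{i_l}\Gamma.$$
Then $Y_\alpha=0$ at $s=0$, and $|Y_\alpha|\le C$ at $s=1$ by bounded geometry. We differentiate the equation $\nabla_s\Gamma'=0$ and commute derivatives. By induction on $l$,
$$\nabla_s^2Y_\alpha+\mathrm{Rm}(Y_\alpha,\Gamma')\Gamma'=G_\alpha.$$
Here $G_\alpha=0$ if $l=1$. In general $G_\alpha$ is a sum of contractions of covariant derivatives of the curvature with $\Gamma'$, $Y_\beta$ and $\nabla_sY_\beta$, for sequences $\beta$ shorter than $\alpha$.

Since the curvature is non-positive, $\partial_s^2|Y_\alpha|\ge-|G_\alpha|$ in the sense of distributions. Taking suprema over $0\le s\le1$, we get
$$\sup|Y_\alpha|\le C+\sup|G_\alpha|.$$
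The equation then gives $|\nabla_s^2Y_\alpha|\le Cr^2|Y_\alpha|+|G_\alpha|$, and
$$\sup|\nabla_sY_\alpha|\le2\sup|Y_\alpha|+\sup|\nabla_s^2Y_\alpha|.$$
By induction, all $Y_\alpha$ and $\nabla_sY_\alpha$ are bounded by powers of $1+r$.

By the chain rule, if a function $f$ and a one-form $\omega$ are tempered, then so are $f(y_s)$ and $\omega(\Gamma'(s,y))$, uniformly in $s$. Moreover $\nabla(r^2)=2\Gamma'(1,\cdot)$, so $r^2$ is tempered. This is the first assertion.

The function $f=r\partial_r\log J=-\Delta(r^2/2)-n$ is therefore tempered, and $f(x)=0$. Hence
$$\log J(y)=\int_0^1f(y_s)\,\frac{ds}s=\int_0^1\!\!\int_0^1df\big(\Gamma'(ss',y)\big)\,ds'\,ds$$
is tempered. So is $\int_{[x,y]}A=\int_0^1A(\Gamma'(s,y))\,ds$. Thus $u_0$ is the exponential of a tempered function, and the differential operator $u_0^{-1}Hu_0$ preserves tempered functions. By \eqref{eq:transport} and induction, each $u_k/u_0$ is tempered. Since $|u_0|=J^{-1/2}$, the second assertion follows.
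\end{proof}

\end{document}
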